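\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{mydef}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\range}{\operatorname{range}}

\begin{document}
\title{The Optimal Number of Newton Steps for Linear and Convex Quadratic Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Solvers for convex quadratic programming (QP) spend their time either multiplying by the data matrices or solving linear systems built from them. The classical oracle lower bounds cover only the first operation, and their worst-case instances are solved by a single linear system. In this paper, we prove lower bounds for all deterministic algorithms that may use both operations, with arbitrary weights in the linear systems. For a normalized QP with $m$ constraints and $n\le m/2$ variables, we show that
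\[
\Theta\Big(\min\Big\{n,\ \sqrt m\,\log\Big(1+\frac1{\epsilon\sqrt m}\Big)\Big\}\Big)
\]
operations are necessary and sufficient to reach accuracy $\epsilon$. The lower bound holds already for linear programming. In this model, therefore, the $O(\sqrt m\log(1/\epsilon))$ bound of interior-point methods is optimal at high accuracy, until it exceeds the cost of reading the data, and the $O(1/\epsilon)$ bound of first-order methods is optimal down to $\epsilon=m^{-1/2}$. Furthermore, we show that in high dimension a strongly convex QP with nonnegativity constraints and condition number $\kappa$ requires $\Omega(\sqrt\kappa\log(1/\epsilon))$ operations. Exact linear solves thus do not improve the worst-case linear rate of accelerated matrix-free methods.
\end{abstract}

\section{Introduction}
Convex quadratic programming (QP), with linear programming (LP) as a special case, is a basic model in finance, statistics and control. We write it as
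\begin{equation}\label{eq:qp}
\min_{x\in\R^n}\ f(x):=\tfrac12x^TQx+c^Tx\qquad\text{s.t.}\qquad Ax\le b\ ,
\end{equation}
where $Q\succeq0$ and $A\in\R^{m\times n}$.

Solvers for \eqref{eq:qp} fall into two families. Interior-point methods (IPMs), active-set methods and the alternating direction method of multipliers (ADMM) solve a linear system in every iteration. For IPMs, $O(\sqrt m\log(1/\epsilon))$ such systems reduce the duality gap by a factor $\epsilon$, a bound from the late 1980s \cite{Ren,KMY,MA}. Matrix-free first-order methods (FOMs) only multiply by $Q$, $A$ and $A^T$. An example is the restarted accelerated primal-dual hybrid gradient method (rAPDHG) of Lu and Yang \cite{LY}.

Lu and Yang show that rAPDHG is optimal among span-respecting FOMs. Their worst-case instances have no inequality constraints, and one linear solve finishes them. Such bounds cannot compare the two families, and they say nothing about the first one. This leaves a basic question:
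\begin{center}\emph{How many linear systems must an algorithm solve in order to solve a QP?}\end{center}
In particular, could a better barrier, weighting or search direction remove the factor $\sqrt m$? Could a method with factorizations converge at a dimension-free rate better than that of rAPDHG?

We answer these questions for deterministic algorithms that access $Q$ and $A$ through products and linear solves, and are otherwise unrestricted. There are two obstacles.
\begin{itemize}
\item A linear solve is a global operation, so a Krylov chain cannot hide the solution. The hardness has to come from the inequalities. We answer every query so that both certificates in Farkas' lemma remain possible.
\item Every answer constrains all later ones. We choose answers that have a few large entries, and use those coordinates to absorb the new constraints. What remains is the same problem with four fewer coordinates.
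\end{itemize}

This paper makes the following contributions.
\begin{itemize}
\item We determine the number of products and solves needed for normalized LP and QP, up to a constant and for all small $\epsilon$ (Theorem \ref{thm:main}). To our knowledge, this is the first proof of the $\sqrt m\log(1/\epsilon)$ barrier that does not prescribe a barrier function, a path or a step rule.
\item We attain the bound with a splitting method that hands over to an IPM at accuracy about $m^{-1/2}$.
\item We prove that linear solves do not improve the accelerated linear rate for strongly convex QP in high dimension. In every dimension, the better of an accelerated FOM and an IPM is optimal up to one logarithm (Theorem \ref{thm:kappa}).
\end{itemize}

\subsection{Related literature}
{\bf FOMs and their lower bounds.} Restarted primal-dual methods converge linearly on LP \cite{AHLL} and QP \cite{LY}, and the cost of a FOM for LP can be bounded through circuit imbalances \cite{CHTV}. Resisting oracles, which we also use, go back to Nemirovski and Yudin \cite{NY}. Lower bounds for matrix-vector products are known for linear equations \cite{Nem} and saddle-point problems \cite{OX}, and recently for randomized linear solvers \cite{DEM,Sha}. None of these allows linear solves.

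{\bf Lower bounds for IPMs.} Todd and Ye \cite{TY} prove an $\Omega(m^{1/3})$ bound for a family of long-step primal-dual methods. Deza, Nematollahi and Terlaky \cite{DNT} come within logarithms of $\sqrt m$ for methods that follow the central path. Allamigeon, Gaubert and Vandame \cite{AGV} show that path-following with a self-concordant barrier is not strongly polynomial. These results concern the geometry of particular trajectories. Ours concern the information that a linear solve reveals.

{\bf Second-order oracles.} Arjevani and Shamir \cite{AS} show that local Hessians do not improve the rate $\sqrt\kappa\log(1/\epsilon)$ for general smooth strongly convex functions. This is the closest precedent for Theorem \ref{thm:kappa}. Their functions hide the nonlinearity along unknown directions. In Theorem \ref{thm:kappa} the objective is quadratic, the constraints are known, and the method may solve the system of any active set.

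{\bf Randomized IPMs.} Lee and Sidford \cite{LS} solve an LP with $\tilde O(\sqrt n\log(1/\epsilon))$ linear systems, using random sketches of leverage scores. We therefore do not expect our bounds to hold for randomized methods when $n\ll m$. When $n$ is proportional to $m$, their bound does not improve on $\sqrt m\log(1/\epsilon)$.

\subsection{Notations}
We write $\|\cdot\|$ for the Euclidean and spectral norms, and $\|v\|_K^2=v^TKv$. The unit vectors are $e_i$, the all-ones vector is $\mathbf 1$, the entrywise product is $\circ$, and the positive part is $[v]_+$. For a subspace $\cL$, $P^\perp$ is the orthogonal projector onto $\cL^\perp$. Constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ are absolute.

\section{Newton-Type Methods for Convex Quadratic Programming}\label{sec:model}
In this section, we define the class of algorithms, state the main theorem and prove its upper bound.

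\begin{mydef}
A \emph{Newton-type method} is a deterministic algorithm that is given $m,n,b,c$, the accuracy and the problem class. It learns about $Q$ and $A$ only through adaptively chosen \emph{queries} of two kinds:
\begin{enumerate}
\item[(i)] a product $Qv$, $Av$ or $A^Tv$;
\item[(ii)] the exact solution $(x,y)$ of
\begin{equation}\label{eq:kkt}
(Q+\sigma I)x+A^Ty=v\ ,\qquad SAx-(I-S)y=w\ ,
\end{equation}
for any vectors $v,w$, any $\sigma\ge0$ and any symmetric matrix $0\preceq S\preceq I$.
\end{enumerate}
If \eqref{eq:kkt} is singular, the answer is arbitrary. All other computation is free.
\end{mydef}

The choice $S=H(I+H)^{-1}$ gives a solve with $Q+\sigma I+A^THA$ for any $H\succeq0$, diagonal or not. This covers the Newton systems of IPMs with any known barrier on the slacks, and the systems in ADMM \cite{OSQP} and in semismooth Newton augmented Lagrangian methods \cite{QPALM}. A diagonal $S$ with entries in $\{0,1\}$ gives the system of an active set or a simplex basis. Each right-hand side counts as one query, and the method does not see the triangular factors.

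\begin{mydef}
Let $\mathcal P(m,n)$ be the class of problems \eqref{eq:qp} with $\|Q\|,\|A\|,\|b\|,\|c\|\le1$ that have an optimal primal-dual pair with $\|x^*\|,\|y^*\|\le1$. A point $x$ is an \emph{$\epsilon$-solution} if $\|[Ax-b]_+\|\le\epsilon$ and $f(x)\le f(x^*)+\epsilon$.
\end{mydef}

Our main result is the following.

\begin{thm}[Optimal number of Newton steps]\label{thm:main}
There are constants $n_0$ and $\epsilon_0>0$ with the following property. Let $n_0\le n\le m/2$ and $0<\epsilon\le\epsilon_0$. The least number of queries with which a Newton-type method can find an $\epsilon$-solution of every problem in $\mathcal P(m,n)$ is
\[
\Theta\Big(\min\Big\{n,\ \sqrt m\,\log\Big(1+\frac1{\epsilon\sqrt m}\Big)\Big\}\Big)\ .
\]
The upper bound holds for all $m$ and $n$. The lower bound holds already for LP with $A^TA=I$.
\end{thm}

For $n=\lfloor m/2\rfloor$, Theorem \ref{thm:main} has three main regimes.
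\begin{itemize}
\item If $\epsilon\ge m^{-1/2}$, the complexity is $\Theta(1/\epsilon)$. Primal-dual FOMs attain this with products alone \cite{CLO}.
\item If $e^{-\sqrt m}\le\epsilon\le1/m$, it is $\Theta(\sqrt m\log(1/\epsilon))$, the bound of short-step IPMs.
\item If $\epsilon\le e^{-\sqrt m}$, it is $\Theta(m)$, the cost of reading the matrices column by column.
\end{itemize}

We prove the lower bound in Section \ref{sec:lower}. The upper bound combines two known tools, Halpern's iteration \cite{Lie} and short-step path-following \cite{KMY,MA}. For $z=(x,y)$, define the monotone $2$-Lipschitz affine map
\[
\mathcal F(z)=(Qx+c+A^Ty,\ b-Ax)\ .
\]
We call $(z,w)$ \emph{$t$-centered with anchor $\bar z=(\bar x,\bar y)$} if $y,w>0$ and
\begin{equation}\label{eq:center}
\mathcal F(z)+t(z-\bar z)=(0,w)\ ,\qquad \big\|y\circ w-\tfrac tm\mathbf 1\big\|\le\tfrac t{4m}\ .
\end{equation}
For $\lambda\in(0,1]$, let $\mathcal G=\mathcal F+\lambda I$, and let $\mathcal B$ be the gradient of $z\mapsto-\frac\lambda m\sum_i\log y_i$. Denote their resolvents by $J_{\mathcal G}$ and $J_{\mathcal B}$. The Peaceman--Rachford map $\mathcal R=(2J_{\mathcal G}-I)(2J_{\mathcal B}-I)$ is nonexpansive, and evaluating it takes one query.

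\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
{\bf Algorithm 1: Splitting followed by path-following.}

{\bf Input:} target $t_*\in(0,1]$ and a small constant $\gamma>0$. Set $\lambda=\max\{t_*,m^{-1/2}\}$.
\begin{enumerate}
\item Set $\zeta_0=0$ and $\zeta_{k+1}=\frac{k+1}{k+2}\mathcal R\zeta_k$. For $k=\lceil1/\lambda\rceil$, set
\[
z=J_{\mathcal B}\zeta_k\ ,\quad w_i=\lambda/(my_i)\ ,\quad \bar z=(\mathcal G(z)+\mathcal B(z))/\lambda\ ,\quad t=\lambda\ .
\]
\item While $t>t_*$: set $t'=(1-\gamma/\sqrt m)t$, solve
\[
\mathcal F(z+\Delta z)+t'(z+\Delta z-\bar z)=(0,w+\Delta w)\ ,\quad w\circ\Delta y+y\circ\Delta w=\tfrac{t'}m\mathbf 1-y\circ w\ ,
\]
and replace $(z,w,t)$ by $(z+\Delta z,w+\Delta w,t')$.
\end{enumerate}
{\bf Output:} $x$.}}
\medskip

After $\Delta w$ is eliminated, the system in Step 2 has the form \eqref{eq:kkt}. The first lemma shows that centered points are bounded and nearly optimal.

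\begin{lem}\label{lem:center}
If $(z,w)$ is $t$-centered and $\|\bar z\|=O(1)$, then $\|z\|=O(1)$ and $x$ is an $O(t)$-solution.
\end{lem}
\begin{proof}
By \eqref{eq:center}, $y^Tw\le2t$. Write $\mathcal F(z^*)=(0,w^*)$, where $w^*\ge0$ and $(y^*)^Tw^*=0$. Monotonicity gives
\[
t\langle z-\bar z,z-z^*\rangle\le\langle w-w^*,y-y^*\rangle\le 2t\ ,
\]
so $\|z\|=O(1)$. Since $b-Ax=w-t(y-\bar y)$, the infeasibility is $O(t)$. Since $Qx+c=-A^Ty-t(x-\bar x)$ and $Ax^*\le b$,
\[
f(x)-f(x^*)\le\langle Qx+c,x-x^*\rangle\le y^T(b-Ax)+O(t)=O(t)\ .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:alg}
Step 1 returns a $\lambda$-centered point with $\|\bar z\|=O(1)$. If $\gamma$ is a small enough absolute constant, every iteration of Step 2 preserves centrality.
\end{lem}
\begin{proof}
The maximal and strongly monotone operator $\mathcal G+\mathcal B$ has a zero $z_\lambda$. It is $\lambda$-centered with anchor $0$, so $\|z_\lambda\|=O(1)$. Hence $\mathcal R$ has the fixed point $\zeta^*=z_\lambda-\mathcal G(z_\lambda)$, of norm $O(1)$. By \cite{Lie}, Halpern's iteration satisfies $\|\zeta_k-\mathcal R\zeta_k\|\le2\|\zeta^*\|/(k+1)=O(\lambda)$. The point $z'=J_{\mathcal G}(2z-\zeta_k)$ satisfies
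\[
\mathcal G(z')+\mathcal B(z)=z-z'=\tfrac12(\zeta_k-\mathcal R\zeta_k)\ .
\]
As $\mathcal G$ is $3$-Lipschitz, $\|\bar z\|\le4\|z-z'\|/\lambda=O(1)$. Condition \eqref{eq:center} holds by the choice of $w$ and $\bar z$.

For Step 2, let $\nu=t/m$, and let $C$ be the bound on $\|z-\bar z\|$ from Lemma \ref{lem:center}. Subtracting \eqref{eq:center} from the first equation and using monotonicity gives
\[
\Delta y^T\Delta w\ge t'\|\Delta z\|^2-(t-t')C\|\Delta z\|\ge-\tfrac12C^2\gamma^2\nu\ .
\]
Put $\xi_i=\sqrt{w_i/y_i}\,\Delta y_i$ and $\chi_i=\sqrt{y_i/w_i}\,\Delta w_i$. The second equation and $y_iw_i\ge\frac34\nu$ give $\|\xi+\chi\|^2\le\frac43(\frac14+\gamma)^2\nu$. For small $\gamma$, therefore,
\[
\|\xi\|^2+\|\chi\|^2\le\big(\tfrac43(\tfrac14+\gamma)^2+C^2\gamma^2\big)\nu\le\nu/4\ .
\]
It follows that $|\Delta y_i|<y_i$ and $|\Delta w_i|<w_i$. The new centrality error is $\|\xi\circ\chi\|\le\nu/8\le t'/(4m)$.
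\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
Take $t_*$ to be a small constant multiple of $\epsilon$. By Lemmas \ref{lem:center} and \ref{lem:alg}, Algorithm 1 returns an $\epsilon$-solution. The number of queries is
\[
O\big(1/\lambda+\sqrt m\log(\lambda/t_*)\big)=O\Big(\sqrt m\log\Big(1+\frac1{\epsilon\sqrt m}\Big)\Big)\ .
\]
Alternatively, $2n$ products reveal $Q$ and $A$.
\end{proof}

\section{Lower Bound for Newton-Type Methods}\label{sec:lower}
In this section, we reduce the lower bound to a game about an unknown subspace $\cL\subseteq\R^d$, and we construct an adversary for that game.

\begin{mydef}
A \emph{subspace query} $(S,r)$, where $0\preceq S\preceq I$ and $r\in\R^d$, asks for $(u,s)\in\cL\times\cL^\perp$ with
\[
Su+(I-S)s=r\ .
\]
A \emph{commitment} is a pair $(X,Y)$ of orthogonal subspaces of $\R^d$, and $\cL$ is \emph{compatible} with it if $X\subseteq\cL\subseteq Y^\perp$. The commitment \emph{settles} the query if there is a nonzero $(u,s,\tau)\in X\times Y\times\R$ with $Su+(I-S)s=\tau r$.
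\end{mydef}

If $\tau\ne0$, then $(u,s)/\tau$ is a correct answer for every compatible $\cL$. If $\tau=0$, the system is singular for every compatible $\cL$, and any answer is allowed. In both cases a single answer serves all compatible subspaces.

When $0\prec S\prec I$, the query can be written as
\begin{equation}\label{eq:K}
u+Ks=v\ ,\qquad K\succ0\ ,
\end{equation}
with $K=S^{-1}-I$ and $v=S^{-1}r$. It is settled exactly when $v\in X+KY$. The case $K=I$ is orthogonal projection.

By Farkas' lemma, exactly one of $\cL$ and $\cL^\perp$ contains a nonnegative vector with first coordinate $1$. The next proposition is the core of the paper. It says that an adversary can keep both alternatives open, with certificates of controlled size.

\begin{prop}\label{prop:game}
Let $d\ge2\cdot10^5$. There is a strategy that responds to any sequence of at most $d/8$ subspace queries with increasing commitments $(X_t,Y_t)$, such that $(X_t,Y_t)$ settles the $t$-th query, $\dim X_t=t$ and $\dim Y_t=3t$. Furthermore, if $R>0$ and
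\begin{equation}\label{eq:range}
1\le t\le\min\Big\{\frac d8,\ \frac{\sqrt d}{300}\log\Big(1+\frac R{\sqrt d}\Big)\Big\}\ ,
\end{equation}
then there are $p,q\in\R^d$ with
\[
p,q\ge0\ ,\qquad p_1=q_1=1\ ,\qquad p\perp Y_t\ ,\qquad q\perp X_t\ ,\qquad\|p\|^2,\|q\|^2\le R\ .
\]
\end{prop}

We need two lemmas. The first shows that every query has an answer with large entries of both signs, whatever the weights are.

\begin{mydef}
Let $G$ be a set of indices. A pair $(u,s)\in\R^N\times\R^N$ is \emph{spiked in $G$} if $u^Ts=0$, $\|u\|^2+\|s\|^2=4$, and there are four distinct indices $i_+,i_-,j_+,j_-\in G$ with
\[
s_{i_+}\ge\tfrac18\ ,\qquad s_{i_-}\le-\tfrac18\ ,\qquad u_{j_+}\ge\tfrac18\ ,\qquad u_{j_-}\le-\tfrac18\ .
\]
\end{mydef}

\begin{lem}\label{lem:spike}
Let $N\ge10^5$, and let $G$ omit at most $N/4+1$ of the $N$ indices. For every $K\succ0$ and $v\in\R^N$, there is a pair $(u,s)$ spiked in $G$ with $v\in\R u+\R Ks$.
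\end{lem}
\begin{proof}
We may assume $v\neq0$. The conclusion is invariant under scaling of $K$, so we may also assume that $W=(I+K)^{-1}$ has trace $N/2$. Let $h=Wv$.

Since $0\prec W\prec I$, at least $N/3$ indices have $W_{ii}\ge\frac14$, and at least $N/3$ have $1-W_{jj}\ge\frac14$. Each row of $W$ has at most $1024$ entries of absolute value above $\frac1{32}$. The vector $h$ has at most $4096$ entries of absolute value above $\|h\|/64$. As $N/3>N/4+1+4096+3\cdot1025$, we can greedily choose distinct $i_+,i_-,j_+,j_-\in G$ such that
\begin{itemize}
\item $W_{ii}\ge\frac14$ for $i=i_\pm$, and $1-W_{jj}\ge\frac14$ for $j=j_\pm$;
\item $|h_k|\le\|h\|/64$ and $|W_{kl}|\le\frac1{32}$ for all chosen indices $k\ne l$.
\end{itemize}
Put $z=-e_{i_+}+e_{i_-}+e_{j_+}-e_{j_-}$ and
\[
u=(I-W)z+\tau h\ ,\qquad s=-Wz+\tau h\ .
\]
Then $u-s=z$. Also $u+Ks=\tau v$, because $KW=I-W$.

The product $u^Ts$ is negative at $\tau=0$ and positive for large $\tau$. Fix $\tau>0$ with $u^Ts=0$. Then $\|u\|^2+\|s\|^2=\|u+s\|^2=\|z\|^2=4$. From $2\tau h=u+s-(I-2W)z$ we get $\tau\|h\|\le2$. Hence
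\[
s_{i_+}\ge\tfrac14-\tfrac3{32}-\tfrac2{64}=\tfrac18\ ,
\]
and the other three inequalities follow in the same way.
\end{proof}

The adversary will use the four spikes to absorb the constraints created by its answer. It records the result as follows.

\begin{mydef}
A \emph{state} consists of a set $\cI\subseteq\{1,\dots,d\}$ containing $1$, two entrywise nonnegative matrices $E,F\in\R^{d\times\cI}$, and a subspace $X\subseteq\ker F^T$. We require that $E^TF=I$, and that in both $E$ and $F$ the rows indexed by $\cI$ form the identity matrix. The commitment of the state is $(X,Y)$, where $Y=(X+\range E)^\perp$.
\end{mydef}

Counting dimensions gives $Y^\perp=X\oplus\range E$ and $X^\perp=Y\oplus\range F$. Consequently,
\begin{equation}\label{eq:mod}
u-EF^Tu\in X\quad\text{for }u\in Y^\perp\ ,\qquad s-FE^Ts\in Y\quad\text{for }s\in X^\perp\ .
\end{equation}
The second lemma shows that, modulo the commitment, a query on $\R^d$ is a query on $\R^{\cI}$.

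\begin{lem}\label{lem:step}
Consider a state with $N=|\cI|\ge10^5$, and let $G\subseteq\cI$ omit at most $N/4+1$ indices. For every subspace query, there is a pair $(u,s)\in\R^\cI\times\R^\cI$ spiked in $G$ such that $(X+\R Eu,\ Y+\R Fs)$ settles the query.
\end{lem}
\begin{proof}
These two subspaces are orthogonal for every spiked pair, since $(Eu)^TFs=u^Ts=0$.

First consider a query of the form \eqref{eq:K}. Let $\mathcal N=Y^\perp\cap KX^\perp$. Then $\R^d=X\oplus KY\oplus\mathcal N$, and this decomposition is orthogonal in the inner product given by $K^{-1}$. In particular $\dim\mathcal N=N$. By \eqref{eq:mod}, $F^T$ is injective on $\mathcal N$. Let $J:\R^\cI\to\mathcal N$ be its inverse, so that $\range(J-E)\subseteq X$. Since $K^{-1}\mathcal N\subseteq X^\perp$,
\[
E^TK^{-1}J=J^TK^{-1}J=:\tilde K^{-1}\succ0\ .
\]
Choose $\tilde v$ with $v\in J\tilde v+X+KY$. Lemma \ref{lem:spike} gives a spiked pair with $\tilde v=\alpha u+\beta\tilde Ks$ for some scalars $\alpha,\beta$. Now $Ju\in Eu+X$. The vector $s'=K^{-1}J\tilde Ks$ lies in $X^\perp$ and has $E^Ts'=s$, so $s'\in Fs+Y$ by \eqref{eq:mod}. As $J\tilde v=\alpha Ju+\beta Ks'$, we conclude that
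\[
v\in(X+\R Eu)+K(Y+\R Fs)\ .
\]

For a general query $(S,r)$, apply the first case to $((1-2\eta)S+\eta I,\,r)$ with $\eta\downarrow0$, and normalize the settling triples to unit length. The set of pairs spiked in $G$ is compact, so the pairs and the triples converge along a subsequence. The limit pair has $u,s\ne0$, hence $Eu\notin X$ and $Fs\notin Y$. The enlarged subspaces therefore converge too, and the limit triple settles $(S,r)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:game}]
Start with $\cI=\{1,\dots,d\}$, $E=F=I$ and $X=\{0\}$. Denote the columns of $E$ and $F$ by $E_l$ and $F_l$, and define
\[
\phi_l=\|E_l-e_l\|^2+\|F_l-e_l\|^2\ ,\qquad\Phi=\sum_{l\in\cI}\phi_l\ .
\]
Each query will remove four indices from $\cI$, so $N=|\cI|\ge d/2\ge10^5$ throughout.

\emph{The update.} Given a query, let $G=\{l\in\cI\setminus\{1\}:\phi_l\le4\Phi/N\}$. This set omits at most $N/4+1$ indices. Take $(u,s)$ and $i_\pm,j_\pm$ from Lemma \ref{lem:step}, and let $\cI'=\cI\setminus\{i_\pm,j_\pm\}$. Because the spikes have both signs, for each $l\in\cI'$ we can choose $i(l)\in\{i_\pm\}$ and $j(l)\in\{j_\pm\}$ with
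\[
s_l+\beta_ls_{i(l)}=0\ ,\quad u_l+\beta_l'u_{j(l)}=0\ ,\qquad\text{where}\quad0\le\beta_l\le8|s_l|\ ,\quad0\le\beta'_l\le8|u_l|\ .
\]
Set
\[
E'_l=E_l+\beta_lE_{i(l)}\ ,\qquad F'_l=F_l+\beta'_lF_{j(l)}\ ,\qquad X'=X+\R Eu\ .
\]
The matrices $E'$ and $F'$ are nonnegative, and their rows indexed by $\cI'$ form the identity. Since the four spike indices are distinct, $E'^TF'=I$. The choice of $\beta'_l$ gives $F'^TEu=0$, so $X'\subseteq\ker F'^T$. Thus we have a new state.

Its subspace $Y'=(X'+\range E')^\perp$ contains $Y$. It also contains $Fs$, by the choice of $\beta_l$ and because $u^Ts=0$. Hence $(X',Y')$ settles the query. The dimensions of $X$ and $Y$ have grown by one and three.

\emph{Growth of $\Phi$.} We have
\[
E'_l-e_l=\big[(E_l-e_l)+\beta_l(E_{i(l)}-e_{i(l)})\big]+\beta_le_{i(l)}\ ,
\]
where the bracket is supported outside $\cI$ and the last term inside $\cI$. The same holds for $F'_l$. Moreover, $\sum_l(\beta_l^2+\beta_l'^2)\le256$, and the spike indices lie in $G$. The triangle inequality for the Frobenius norm gives
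\[
\Phi'\le\big(\sqrt\Phi+16\sqrt{4\Phi/N}\big)^2+256\le e^{91/\sqrt d}\,\Phi+256\ .
\]
After $t$ queries, therefore, $\Phi\le256\,t\,e^{91t/\sqrt d}$.

\emph{The certificates.} Take $p=E_1$ and $q=F_1$. Only the bound on their norms remains to be checked. With $\theta=R/\sqrt d$, condition \eqref{eq:range} gives
\[
\|p\|^2,\|q\|^2\le1+\Phi\le257\,t\,e^{91t/\sqrt d}\le\sqrt d\,\sqrt{1+\theta}\,\log(1+\theta)\le\sqrt d\,\theta=R\ .\qedhere
\]
\end{proof}

We can now complete the proof of the main theorem.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
Let $d=m$, $R=1/(3\epsilon)\ge1$ and $\Lambda=\operatorname{diag}(1,-1,\dots,-1)$. For an isometry $U:\R^n\to\R^m$ with range $\cL$, consider the LP
\begin{equation}\label{eq:lp}
Q=0\ ,\qquad A=\Lambda U\ ,\qquad b=e_1/\sqrt R\ ,\qquad c=-A^Te_1/\sqrt R\ .
\end{equation}

\emph{Simulation.} We run the strategy of Proposition \ref{prop:game}. Alongside it, we define $U$ gradually, as an isometry from a subspace $V\subseteq\R^n$ onto the current $X$. Each subspace query enlarges $X$ by one dimension, and we then enlarge $V$ by any one dimension. In particular, one dummy query is enough to bring any given vector into $V$. The queries of the method are answered as follows.
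\begin{itemize}
\item For $Av$, bring $v$ into $V$ and return $\Lambda Uv$.
\item For $A^Tv$, query the orthogonal projection $u\in X$ of $\Lambda v$ onto $\cL$, and return $U^{-1}u$. We fix $c$ in this way before the method starts.
\item For \eqref{eq:kkt}, bring $v$ into $V$. Put $u=Ux$ and $S'=\Lambda S\Lambda$. The first equation says that $\Lambda y=Uv-\sigma u-s$ for some $s\in\cL^\perp$. The second then reads
\[
\big(S'+\sigma(I-S')\big)u+(I-S')s=\Lambda w+(I-S')Uv\ .
\]
After multiplication by $(I+\sigma(I-S'))^{-1}$, this is a subspace query. Once it is settled, either \eqref{eq:kkt} is singular, or we have an answer in $X\times Y$, which determines $(x,y)$.
\end{itemize}
Thus $T$ queries of the method cost $t\le2T+1$ subspace queries. All answers are valid for every extension of $U$ whose range is compatible with the final commitment.

Suppose that
\begin{equation}\label{eq:few}
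2T+1\le\min\Big\{\frac n4,\ \frac{\sqrt m}{300}\log\Big(1+\frac1{3\epsilon\sqrt m}\Big)\Big\}\ .
\end{equation}
Then Proposition \ref{prop:game} supplies $p$ and $q$. Since $t+1\le n\le m-3t-1$, there are two compatible subspaces of dimension $n$, one containing $p$ and one orthogonal to $q$. Extend $U$ onto each of them. The method returns the same point $x$ on both instances.

\emph{Case $p\in\cL$.} The pair $x^*=U^Tp/\sqrt R$, $y^*=e_1/\sqrt R$ satisfies the optimality conditions, so \eqref{eq:lp} lies in $\mathcal P(m,n)$. The optimal value is $-1/R=-3\epsilon$. Hence an $\epsilon$-solution has $c^Tx\le-2\epsilon$.

\emph{Case $q\perp\cL$.} The pair $x^*=0$, $y^*=(q-e_1)/\sqrt R$ satisfies the optimality conditions, so \eqref{eq:lp} again lies in $\mathcal P(m,n)$. An $\epsilon$-solution has $c^Tx=-(y^*)^T(Ax-b)\ge-\epsilon$.

The method fails on one of the two instances. Every correct method therefore violates \eqref{eq:few}, which proves the bound for large $n_0$ and small $\epsilon_0$.
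\end{proof}

\section{Lower Bound in Terms of the Condition Number}\label{sec:kappa}
Section \ref{sec:lower} measures hardness by the dimension. In this section, we measure it by the condition number, which governs the linear rate of FOMs. Let $\mathcal Q(n,\kappa)$ be the class of problems
\begin{equation}\label{eq:nn}
\min_{x\ge0}\ \tfrac12x^TQx+c^Tx\ ,\qquad\kappa^{-1}I\preceq Q\preceq I\ ,\quad\|c\|_\infty\le1\ ,\quad\|x^*\|\le1\ .
\end{equation}
Here $A=-I$ and $b=0$ are known. Without the constraint $x\ge0$, one query would solve the problem.

\begin{thm}\label{thm:kappa}
There are constants $n_0,\kappa_0,C$ with the following property. Let $n\ge n_0$, $\kappa\ge\kappa_0$ and $0<\epsilon\le\kappa^{-1/2}$. Let $T^*$ be the least number of queries with which a Newton-type method can find $x$ with $\|x-x^*\|\le\epsilon$ on every problem in $\mathcal Q(n,\kappa)$. Then
\begin{enumerate}
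\item[(i)] $T^*=O\big(\min\{n,\ \sqrt\kappa\log(1/\epsilon),\ \sqrt n\log(n/\epsilon)\}\big)$;
\item[(ii)] $T^*=\Omega\big(\min\{n,\ \sqrt n\log(1+\sqrt{\kappa/n})\}\big)$, and in particular $T^*=\Omega(\min\{\sqrt\kappa,\sqrt n\})$;
\item[(iii)] $T^*=\Theta\big(\sqrt\kappa\log(1/\epsilon)\big)$ if $n\ge C\kappa^{5/2}\log^3(1/\epsilon)$.
\end{enumerate}
\end{thm}

To compare with \cite{LY}, scale the constraints of \eqref{eq:nn} to $A=-\kappa^{-1/2}I$. The formulas for the smoothed duality gap in \cite[Section 3]{LY}, with smoothing parameter $1/\kappa$, give a quadratic growth constant of at least $1/(4\kappa)$. By \cite[Theorem 1]{LY}, rAPDHG then contracts the distance to optimality by a constant factor every $O(\sqrt\kappa)$ iterations. Part (iii) shows that this rate remains optimal when the competing methods may solve a new linear system in every iteration.

Our instances have the form
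\begin{equation}\label{eq:Q}
Q=\tfrac13\big(B^TP^\perp B+\mu I\big)\ ,\qquad\mu=3/\kappa\ ,
\end{equation}
where $\cL\subseteq\R^d$ is unknown and $B\in\R^{d\times n}$ is known, with $\|B\|^2\le2$. They satisfy $\kappa^{-1}I\preceq Q\preceq I$.

\begin{lem}\label{lem:sim}
For \eqref{eq:Q} and $A=-I$, every query can be answered with one subspace query of the form \eqref{eq:K}.
\end{lem}
\begin{proof}
A product needs at most one orthogonal projection. In \eqref{eq:kkt}, put $s=P^\perp Bx$ and $\lambda=\sigma+\mu/3$. Then $y=\lambda x+\frac13B^Ts-v$. The second equation becomes $x=x_0-DB^Ts$, where $x_0$ is known and $D=\frac13(S+\lambda(I-S))^{-1}(I-S)\succeq0$. Hence $u=Bx-s\in\cL$ satisfies $u+(I+BDB^T)s=Bx_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kappa} (i) and (ii)]
(i) The first bound comes from reading $Q$. The accelerated projected gradient method started at $0$ needs $O(\sqrt\kappa\log(\kappa/\epsilon))$ products \cite{Nes}, and $\kappa\le\epsilon^{-2}$. For the third bound, dividing $c$ by $2\sqrt n$ gives a problem in $\mathcal P(n,n)$. By strong convexity, an $\epsilon'$-solution of that problem is within $2\sqrt{\kappa\epsilon'}$ of its minimizer. Apply the upper bound of Theorem \ref{thm:main} with $\epsilon'=\epsilon^2/(16n\kappa)$.

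(ii) Take $d=n$, $B=I$ and $c=-\mu e_1/3$. Complementary slackness gives
\[
\|P^\perp x^*\|^2+\mu\|x^*\|^2=\mu x_1^*\ .
\]
Hence $\|x^*\|\le1$ and $3f(x^*)=-\mu x_1^*/2$. Let $R=1/(2\sqrt\mu)$, and suppose that the number of queries satisfies \eqref{eq:range}. By Lemma \ref{lem:sim} and Proposition \ref{prop:game}, the method cannot distinguish $\cL=X+\R p$ from $\cL=X$.

In the first case, $3f(x^*)\le\min_{\alpha\ge0}3f(\alpha p)=-\mu/(2\|p\|^2)$, so $x_1^*\ge1/R=2\sqrt\mu$. In the second case, $x_1^*\le q^Tx^*=q^TP^\perp x^*\le\sqrt{R\mu x_1^*}$, so $x_1^*\le\sqrt\mu/2$. The two values differ by more than $2\epsilon$, so the method fails on one instance.
\end{proof}

For part (iii), the adversary again maintains two vectors $p\perp Y$ and $q\perp X$, but now lets their inner product decay geometrically. The next lemma gives a perturbation of $p$ and $q$ that is large enough to survive a query.

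\begin{lem}\label{lem:answer}
Let $(X,Y)$ be a commitment with $\dim X+\dim Y\le d-3$, and let $p\perp Y$ and $q\perp X$. For a query \eqref{eq:K}, put $\mathcal W=X+KY+\operatorname{span}\{v,p,Kq\}$. Suppose that
\[
\Delta p\perp K^{-1}\mathcal W\ ,\qquad\Delta q\perp\mathcal W\ ,\qquad\|\Delta p\|_{K^{-1}}\|\Delta q\|_K\ge|2p^Tq+\Delta p^T\Delta q|\ .
\]
Then $X$ and $Y$ can each be enlarged by at most one dimension to a commitment $(X',Y')$ that settles the query and has $p+\Delta p\perp Y'$ and $q+\Delta q\perp X'$.
\end{lem}
\begin{proof}
Multiply $X,v,p,\Delta p$ by $K^{-1/2}$, and $Y,q,\Delta q$ by $K^{1/2}$. This reduces the lemma to $K=I$. Let $\mathcal N=(X+Y)^\perp$, which contains $\Delta p$ and $\Delta q$. Replace $v,p,q$ by their projections onto $\mathcal N$. This preserves $p^Tq$, and the three projections are orthogonal to $\Delta p$ and $\Delta q$. If now $v=0$, no enlargement is needed. Otherwise we may assume $\|v\|=1$.

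Write $p=\alpha v+p_\perp$ and $q=\beta v+q_\perp$ with $p_\perp,q_\perp\perp v$. Let $p'=p+\Delta p$ and $q'=q+\Delta q$. By the Cauchy--Schwarz inequality,
\begin{align*}
\sqrt{(\|p'\|^2-\alpha^2)(\|q'\|^2-\beta^2)}&\ge\|p_\perp\|\|q_\perp\|+\|\Delta p\|\|\Delta q\|\\
&\ge|\alpha\beta-p^Tq|+|2p^Tq+\Delta p^T\Delta q|\ \ge\ |\alpha\beta+p'^Tq'|\ .
\end{align*}
Taking a Schur complement shows that
\[
\begin{pmatrix}1&\alpha&-\beta\\ \alpha&\|p'\|^2&p'^Tq'\\ -\beta&p'^Tq'&\|q'\|^2\end{pmatrix}\succeq0\ .
\]
So this is a Gram matrix. As $\dim\mathcal N\ge3$, there is a unit vector $w\in\mathcal N$ with $w^Tp'=\alpha$ and $w^Tq'=-\beta$. Take $X'=X+\R(v+w)$ and $Y'=Y+\R(v-w)$.
\end{proof}

The perturbations come from an $\ell_1$-regularized problem. For weights $a\in\R^d_+$, consider
\begin{equation}\label{eq:lasso}
\min_{x\in\R^d}\ \tfrac12\|P^\perp x\|^2+\tfrac\mu2\|x\|^2-\mu x_1+\sum_ia_i|x_i|\ .
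\end{equation}
Optimality along the ray through the minimizer $x^*$ gives $\mu\|x^*\|^2\le\mu x_1^*$, so $\|x^*\|\le1$. Now take $B=(I,\,-I)$ and $c=\frac13(a-\mu e_1,\ a+\mu e_1)$ in \eqref{eq:nn} and \eqref{eq:Q}. The resulting QP has the minimizer $([x^*]_+,[-x^*]_+)$, and it lies in $\mathcal Q(2d,\kappa)$ if $\|a\|_\infty\le1$. Padding $B$ and $c$ with zeros gives any $n\ge2d$.

For $\zeta\in\R^d$, let $\nu(\zeta)$ be its projection onto the box $[-a,a]$, and define
\[
x(\zeta)=\zeta-\nu(\zeta)\ ,\qquad q(\zeta)=\mu x(\zeta)+\nu(\zeta)\ ,\qquad p(\zeta)=x(\zeta)+q(\zeta)=\zeta+\mu x(\zeta)\ .
\]
These maps are continuous and odd, and they act coordinatewise. The vector $\nu(\zeta)$ is a subgradient of the $\ell_1$ term at $x(\zeta)$. Hence
\begin{equation}\label{eq:opt}
p(\zeta)-\mu e_1\in\cL\quad\text{and}\quad q(\zeta)-\mu e_1\in\cL^\perp\qquad\Longrightarrow\qquad x(\zeta)\text{ solves \eqref{eq:lasso}}\ ,
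\end{equation}
because the two conditions give $P^\perp x(\zeta)=\mu e_1-q(\zeta)$.

The last lemma finds, for any weight matrix $K$, a perturbation whose two norms have a large product and whose inner product is small. It combines a sparse part that may leave the box with a dense part inside it.

\begin{lem}\label{lem:block}
Let $\mu\le1$, $\rho>0$ and $K\succ0$. Let $\mathcal U\subseteq\R^d$ be a subspace, let $h>2\dim\mathcal U$ be an integer, and let $M=\lceil h/\mu\rceil$. Suppose that $a_i=\bar a:=\rho\sqrt{\mu/M}$ on a block of $(2M+1)h$ coordinates. Then there is $\zeta$ supported on that block with
\[
p(\zeta),q(\zeta)\perp\mathcal U\ ,\qquad\|p(\zeta)\|_{K^{-1}}\|q(\zeta)\|_K\ge\sqrt\mu\,\rho^2\ ,\qquad0\le p(\zeta)^Tq(\zeta)\le6\mu\rho^2\ .
\]
\end{lem}
\begin{proof}
Split the block into $2M+1$ groups of size $h$. By the Borsuk--Ulam theorem, a continuous odd map from a sphere in $\R^h$ to $\R^{h-1}$ has a zero. So each group $l$ supports a vector $\zeta_l$ with $\|\zeta_l\|=\rho$ and $\zeta_l,\nu(\zeta_l)\perp\mathcal U$. The vectors $p_l=p(\zeta_l)$ and $q_l=q(\zeta_l)$ are then orthogonal to $\mathcal U$, and $p_l^T\zeta_l\ge\rho^2$.

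Number the groups so that $\Gamma=\|p_0\|_{K^{-1}}$ is the largest of the norms $\|p_l\|_{K^{-1}}$. Arrange the other groups in $M$ pairs. For the $k$-th pair $\{l,l'\}$, choose
\[
w_k=(\bar a/\rho)(\alpha\zeta_l+\alpha'\zeta_{l'})\qquad\text{with}\qquad\max\{|\alpha|,|\alpha'|\}=1\ ,\quad w_k^TK^{-1}p_0=0\ .
\]
If, say, $|\alpha|=1$, then $\bar a\rho\le|w_k^Tp_l|\le\Gamma\|w_k\|_K$. By averaging over signs, some $w=\sum_k\pm w_k$ satisfies
\[
\|q_0+w\|_K^2\ge\sum_k\|w_k\|_K^2\ge M\bar a^2\rho^2/\Gamma^2=\mu\rho^4/\Gamma^2\ .
\]

Let $\zeta=\zeta_0+w$. As $\|w\|_\infty\le\bar a$, we have $p(\zeta)=p_0+w$ and $q(\zeta)=q_0+w$. Since $\|p_0+w\|_{K^{-1}}\ge\Gamma$, the first two claims follow.

For the third claim, $p(\zeta)$ and $q(\zeta)$ have the same signs, so their inner product is nonnegative. Moreover, $\|p_0\|\le2\rho$, $\|q_0\|\le\mu\rho+\bar a\sqrt h\le2\mu\rho$ and $\|w\|^2\le2M\bar a^2=2\mu\rho^2$. Hence $p(\zeta)^Tq(\zeta)=p_0^Tq_0+\|w\|^2\le6\mu\rho^2$.
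\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kappa} (iii)]
The upper bound is part (i). Take $\kappa_0$ so large that $\delta:=12\sqrt\mu\le\frac12$ and $\epsilon<\frac1{32}$. Suppose that a method makes
\[
T=\Big\lfloor\frac{\log(1/\epsilon)}{2\delta}\Big\rfloor=\Theta\big(\sqrt\kappa\log(1/\epsilon)\big)
\]
queries. Put $h=8T+5$ and $g_t=\frac14\mu(1-\mu)(1-\delta)^t$.

\emph{The instance.} The coordinates of $\R^d$ consist of coordinate $1$, $T$ blocks, and $T+1$ \emph{free groups} of size $h$. Block $t$ has the size and the weights of Lemma \ref{lem:block} for $\rho^2=2g_{t-1}/\sqrt\mu$. All other weights are zero. Then $\|a\|_\infty\le1$ and $d=O(\kappa T^3)$, so $2d\le n$ if $C$ is large. The weights, and hence $c$, are fixed in advance.

\emph{The invariant.} After $t$ queries, we hold a commitment that settles all of them, with $\dim X,\dim Y\le t$. We also hold a vector $\zeta$ supported on coordinate $1$, the first $t$ blocks and the first $t$ free groups. The vectors $\hat p=p(\zeta)-\mu e_1$ and $\hat q=q(\zeta)-\mu e_1$ satisfy
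\[
\hat p\perp Y\ ,\qquad\hat q\perp X\ ,\qquad\hat p^T\hat q=-g_t\ .
\]
For $t=0$ this holds with $X=Y=\{0\}$ and $\zeta=e_1/2$.

By Lemma \ref{lem:sim}, we may take query $t$ to have the form \eqref{eq:K}. Define $\mathcal W$ as in Lemma \ref{lem:answer}, using $\hat p$ and $\hat q$. The subspace $\mathcal U=\mathcal W+K^{-1}\mathcal W$ has dimension at most $4T+2$. Add to $\zeta$ the vector given by Lemma \ref{lem:block} on block $t$. The resulting increments $\Delta p$ and $\Delta q$ are orthogonal to $\mathcal U$, and
\[
\|\Delta p\|_{K^{-1}}\|\Delta q\|_K\ge2g_{t-1}\ ,\qquad0\le\Delta p^T\Delta q\le\delta g_{t-1}\ .
\]
So Lemma \ref{lem:answer} settles the query and keeps $\hat p\perp Y$ and $\hat q\perp X$. The supports are disjoint, so now $\hat p^T\hat q=-g_{t-1}+\Delta p^T\Delta q\le-g_t$.

Since $h>2T$, every free group supports a nonzero vector $\xi\perp X+Y$. Adding such a vector on an unused free group to $\zeta$ adds $(1+\mu)\xi$ to $\hat p$ and $\mu\xi$ to $\hat q$. This raises $\hat p^T\hat q$ by $\mu(1+\mu)\|\xi\|^2$. We use free group $t$ in this way to make $\hat p^T\hat q=-g_t$, which restores the invariant.

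\emph{Two solutions.} After the last query, choose $\xi\perp X+Y$ on the last free group with $\mu(1+\mu)\|\xi\|^2=g_T$. For each of $\zeta\pm\xi$, the corresponding vectors satisfy $\hat p_\pm\perp Y$, $\hat q_\pm\perp X$ and $\hat p_\pm\perp\hat q_\pm$. Thus $\cL_\pm=X+\R\hat p_\pm$ is compatible with the commitment and orthogonal to $\hat q_\pm$. By \eqref{eq:opt}, the minimizer of \eqref{eq:lasso} for $\cL_\pm$ is $x(\zeta)\pm\xi$. The squared distance between the two minimizers of \eqref{eq:nn} is
\[
2\|\xi\|^2\ge\tfrac18(1-\delta)^T\ge\tfrac18e^{-2\delta T}\ge\epsilon/8>4\epsilon^2\ .
\]
The method returns the same point on both instances, so it fails on one of them.
\end{proof}

\section{Conclusion}
We have determined, up to a constant, how many products and linear solves a deterministic method needs for normalized LP and convex QP. First-order methods are optimal down to accuracy $m^{-1/2}$. Path-following is optimal from there until it becomes cheaper to read the data. For strongly convex QP in high dimension, linear solves do not improve the accelerated linear rate.

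These are worst-case oracle bounds over real matrices. They do not apply to algorithms that inspect the entries or exploit sparsity. Two questions remain open. The first is whether randomization can beat $\sqrt m\log(1/\epsilon)$ when $n$ is proportional to $m$. The second is how to close the logarithmic gap that Theorem \ref{thm:kappa} leaves in some dimensions below the threshold of part (iii).

\begin{thebibliography}{99}\small
\bibitem{AGV} X. Allamigeon, S. Gaubert, and N. Vandame, \emph{No self-concordant barrier interior point method is strongly polynomial}, STOC, 2022.
\bibitem{AHLL} D. Applegate, O. Hinder, H. Lu, and M. Lubin, \emph{Faster first-order primal-dual methods for linear programming using restarts and sharpness}, Math. Program. 201 (2023).
\bibitem{AS} Y. Arjevani and O. Shamir, \emph{Oracle complexity of second-order methods for finite-sum problems}, ICML, 2017.
\bibitem{CLO} Y. Chen, G. Lan, and Y. Ouyang, \emph{Optimal primal-dual methods for a class of saddle point problems}, SIAM J. Optim. 24 (2014).
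\bibitem{CHTV} R. Cole, C. Hertrich, Y. Tao, and L. A. V\'egh, \emph{A first order method for linear programming parameterized by circuit imbalance}, arXiv:2311.01959.
\bibitem{DEM} M. Derezi\'nski, E. N. Epperly, and R. A. Meyer, \emph{The matrix-vector complexity of $Ax=b$}, arXiv:2602.04842.
\bibitem{DNT} A. Deza, E. Nematollahi, and T. Terlaky, \emph{How good are interior point methods? Klee--Minty cubes tighten iteration-complexity bounds}, Math. Program. 113 (2008).
\bibitem{QPALM} B. Hermans, A. Themelis, and P. Patrinos, \emph{QPALM: a proximal augmented Lagrangian method for nonconvex quadratic programs}, Math. Program. Comput. 14 (2022).
\bibitem{KMY} M. Kojima, S. Mizuno, and A. Yoshise, \emph{A polynomial-time algorithm for a class of linear complementarity problems}, Math. Program. 44 (1989).
\bibitem{LS} Y. T. Lee and A. Sidford, \emph{Path finding methods for linear programming}, FOCS, 2014.
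\bibitem{Lie} F. Lieder, \emph{On the convergence rate of the Halpern-iteration}, Optim. Lett. 15 (2021).
\bibitem{LY} H. Lu and J. Yang, \emph{A practical and optimal first-order method for large-scale convex quadratic programming}, arXiv:2311.07710.
\bibitem{MA} R. D. C. Monteiro and I. Adler, \emph{Interior path following primal-dual algorithms. Part II: Convex quadratic programming}, Math. Program. 44 (1989).
\bibitem{Nem} A. Nemirovski, \emph{Information-based complexity of linear operator equations}, J. Complexity 8 (1992).
\bibitem{NY} A. Nemirovski and D. Yudin, \emph{Problem Complexity and Method Efficiency in Optimization}, Wiley, 1983.
\bibitem{Nes} Y. Nesterov, \emph{Introductory Lectures on Convex Optimization}, Kluwer, 2004.
\bibitem{OX} Y. Ouyang and Y. Xu, \emph{Lower complexity bounds of first-order methods for convex-concave bilinear saddle-point problems}, Math. Program. 185 (2021).
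\bibitem{Ren} J. Renegar, \emph{A polynomial-time algorithm, based on Newton's method, for linear programming}, Math. Program. 40 (1988).
\bibitem{Sha} O. Shamir, \emph{A simple complexity lower bound for solving $Ax=b$}, arXiv:2609.10874.
\bibitem{OSQP} B. Stellato, G. Banjac, P. Goulart, A. Bemporad, and S. Boyd, \emph{OSQP: an operator splitting solver for quadratic programs}, Math. Program. Comput. 12 (2020).
\bibitem{TY} M. J. Todd and Y. Ye, \emph{A lower bound on the number of iterations of long-step primal-dual linear programming algorithms}, Ann. Oper. Res. 62 (1996).
\end{thebibliography}
\end{document}
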